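\documentclass[final]{siamart}

\usepackage{amsmath,amssymb}

\newsiamthm{assumption}{Assumption}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\beps}{\boldsymbol{\varepsilon}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\by}{{\bf y}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bV}{{\bf V}}
\newcommand{\RM}{{\bf RM}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{Weakly imposed symmetry and nearly linear time solvers for linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  The finite element equations of linear elasticity are shown to be solvable in nearly linear time on domains of arbitrary shape and
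  topology. The mesh may be any shape-regular refinement of a quasi-uniform triangulation whose vertex patches are connected through
  element sides. For $n$ elements, a randomized algorithm reduces the energy error by a factor $\tau$ in
  $O (n \log^c n \, \log (1/\tau))$ arithmetic operations, in every fixed dimension and for every position of the Dirichlet boundary.
  Korn's constant of the domain does not enter this bound. The result includes well-shaped, stiffly connected trusses.
  Korn's inequality is used on vertex patches only and leads to a network of rigid body modes. Relaxing the balance of moments at a length
  scale $\ell$ turns this network into scalar graph Laplacians on cubes of nearly that size. Doubling $\ell$ halves the bound on the
  number of interface unknowns and costs a factor four in the condition number, which a W-cycle just compensates. For clamped bodies and
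  Taylor-Hood elements, the same complexity is obtained uniformly up to the incompressible limit and independently of the inf-sup
  constant of the domain.
\end{abstract}

\section{Introduction}
\label{sec-introduction}

The subject of this paper is the cost of solving the finite element equations of linear elasticity when nothing is known about the body
except that it has been triangulated by well-shaped elements. It may be slender, perforated or a lattice of thin beams. We show that
$O (n \log^c n \, \log (1/\tau))$ operations suffice to reach the relative accuracy $\tau$ on a mesh with $n$ elements, provided that the
mesh is a shape-regular refinement of a quasi-uniform one without hinges. The constants involved are local ones. A second result of the
same form covers (nearly) incompressible materials with clamped boundary and, in particular, Stokes flow in an arbitrary pore geometry.

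For scalar diffusion problems such a bound is due to Boman, Hendrickson and Vavasis \cite{BomHenVav:08}, who compare the stiffness
matrix with a graph Laplacian and apply the solver of Spielman and Teng \cite{SpiTen:14}. The extension to elasticity has, to our
knowledge, remained open. One may precondition each displacement component by a Laplacian \cite{Bla:94}, but the iteration bound is then
proportional to Korn's constant, which can be of order $n$. Most of the work on bounds without this constant is formulated for trusses
made of well-shaped simplices of uniform size, which corresponds to piecewise linear elements. Based on \cite{ShkTol:08}, Daitch and
Spielman \cite{DaiSpi:07} reach $n^{5/4}$ operations, up to logarithms, in two dimensions. In three dimensions, Kyng, Peng, Schwieterman
and Zhang \cite{KynPenSchZha:18} obtain $k^{1/3} n^{5/3}$ for unions of $k$ convex pieces of bounded aspect ratio. Nested dissection with
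fast matrix multiplication \cite{LipRosTar:79} gives the exponent $\omega (d-1)/d$ in dimension $d$, where $\omega$ is the exponent of
matrix multiplication. For $d = 3$ this is at least $4/3$, whatever the value of $\omega$. Some geometric hypothesis is to be expected,
since Kyng and Zhang \cite{KynZha:17} have shown that general two-dimensional trusses are as hard as general sparse linear systems. For the
Stokes system, the inf-sup constant plays the role of Korn's constant. It degenerates on elongated domains \cite{ChiOls:00}, and so does
the usual preconditioning of the pressure by its mass matrix.

Our starting point is the work of Bertrand, Kober, Moldenhauer and Starke \cite{BerKobMolSta:18} on a posteriori error estimation. They
reconstruct the stress row by row in spaces designed for scalar problems and impose its symmetry only weakly. A partition of unity then
allows them to subtract a separate rotation, or a separate pressure constant, on each vertex patch, so that only the Korn and dev-div
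constants of the patches appear. We use this localization to pass to a network with one rigid body mode per vertex, and then weaken the
symmetry further, one length scale after the other. At each scale the problem becomes scalar on the cubes of a grid, and their interiors
are removed by the approximate Gaussian elimination of \cite{KynSac:16,DurKynPeeRaoSac:17}. Networks of rigid body modes have been used for
algebraic multigrid by Kogler and Sch\"oberl \cite{KogSch:22}. The polynomial recursion which connects our levels is that of Axelsson and
Vassilevski \cite{AxeVas:90}, and recursive preconditioning combined with elimination is also the framework of \cite{SpiTen:14}. The new
element is a hierarchy for which the loss in the condition number and the gain in size balance on every geometry.

Our bounds count operations in exact arithmetic. The powers of the logarithm are not optimized, and no claim about practical performance is
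made. If the triangulation which describes the geometry is not quasi-uniform, the bounds are multiplied by the ratio of its largest to its
smallest element diameter. Uniformity in the incompressible limit is proved for clamped boundaries only.

Section \ref{sec-setting} introduces the discrete problem and the assumptions. The two estimates on vertex patches are derived in Section
\ref{sec-patch}, and the first of them leads to the network of rigid body modes in Section \ref{sec-network}. Section \ref{sec-tools}
provides separators, scalar elimination and the W-cycle. These are combined for compressible materials and trusses in Section
\ref{sec-compressible}. The incompressible limit is treated in Section \ref{sec-incompressible}.

\section{Finite element equations of linear elasticity and assumptions on the triangulation}
\label{sec-setting}

Let $\cT_H$ be a conforming simplicial triangulation in $\R^d$, $d \geq 2$, and assume that the interior $\Omega$ of the union of its
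elements is connected. This triangulation only has to resolve the geometry, the boundary conditions and the material. The computation takes
place on a conforming simplicial triangulation $\cT_h$ of $\Omega$ with $n \geq 2$ elements, each of which is contained in a known element of
$\cT_H$. Both triangulations are shape-regular. The choice $\cT_h = \cT_H$ is allowed, and so is arbitrarily strong local refinement. We
scale the diameters $H_T$ of the elements $T \in \cT_H$ such that
\begin{equation}
  \max_{T \in \cT_H} H_T = 1 \quad \mbox{and set} \quad \Lambda = \max_{T \in \cT_H} H_T^{-1} \: .
\end{equation}
The set of vertices of $\cT_H$ is denoted by $\cV$, the hat function of $z \in \cV$ by $\phi_z$ and its support by $\omega_z$. Sums over $T$
extend over $\cT_H$, and sums over $z \in T$ over the vertices of $T$.

The Dirichlet boundary $\Gamma_D$ is a possibly empty union of closed boundary sides of $\cT_H$. Let $\bV_h$ consist of the continuous vector
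fields which are piecewise polynomial of a fixed positive degree on $\cT_h$ and vanish on $\Gamma_D$. We look for $\bu_h \in \bV_h$ with
\begin{equation}
  a ( \bu_h , \bv ) = f (\bv) \quad \mbox{for all } \bv \in \bV_h \: ,
  \label{eq:problem}
\end{equation}
where the symmetric bilinear form $a$ is assembled from element matrices and satisfies
\begin{equation}
  a ( \bv , \bv ) \simeq \sum_T \mu_T \| \beps (\bv) \|_T^2 \quad \mbox{for all } \bv \in \bV_h
  \label{eq:material}
\end{equation}
with given numbers $\mu_T > 0$. Here, $\beps (\bv)$ is the symmetric gradient and $\| \cdot \|_T$ the norm of $L^2 (T)$. The kernel of
$\beps$ is the space $\RM$ of rigid body modes, i.e., of affine fields on $\R^d$ with anti-symmetric gradient. If $\Gamma_D = \emptyset$, we
require that $f$ vanishes on $\RM$.

\begin{assumption}
  \label{ass-patch}
  There is a constant $c_\mu > 0$ and, for each $z \in \cV$, an element $T_z \subset \omega_z$ such that every element
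  $T \subset \omega_z$ is joined to $T_z$ by a chain of elements $T' \subset \omega_z$ with $\mu_{T'} \geq c_\mu \mu_T$ in which
  consecutive members share a side. If $z \in \Gamma_D$, then $T_z$ has a side in $\Gamma_D$.
\end{assumption}

If the numbers $\mu_T$ are comparable, this only says that each patch is connected through sides, which is the stiff connectivity of
\cite{DaiSpi:07,KynPenSchZha:18}. In general it is a quasi-monotonicity condition which permits jumps of any size. Together with shape
regularity, it implies that each patch consists of a bounded number of elements of comparable diameter.

The constants hidden in $\lesssim$, $\simeq$ and $O (\cdot)$ depend only on $d$, the polynomial degree, the shape regularity, $c_\mu$ and the
constants in (\ref{eq:material}), all of which are regarded as fixed and known. The symbol $\tO (\cdot)$ hides, in addition, a fixed power of
$\log n$. Symmetric matrices are identified with their quadratic forms $A [x] = x^T A x$ and ordered by $\preceq$ accordingly. We write
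$A \approx_\delta A'$ if $e^{- \delta} A' \preceq A \preceq e^\delta A'$. The following form of the auxiliary space lemma (cf.\ \cite{Xu:96})
will be used twice.

\begin{lemma}
  \label{lemma-auxiliary}
  Let $A$ be positive semi-definite and $E$ positive definite on a finite-dimensional space $X$, let $N$ be positive definite on a
  finite-dimensional space $Y$, and let $\Pi : Y \rightarrow X$ be linear. Assume that $A [v + \Pi y] \leq c_1 ( E [v] + N [y] )$ for all
  $v \in X$, $y \in Y$, and that every $u \in X$ equals, up to an element of $\ker A$, a sum $v + \Pi y$ with
  $E [v] + N [y] \leq c_2 A [u]$. Then the nonzero eigenvalues of $( E^{-1} + \Pi N^{-1} \Pi^T ) A$ lie in $[ 1/c_2 , c_1 ]$.
\end{lemma}

\begin{proof}
  The inverse of $P = E^{-1} + \Pi N^{-1} \Pi^T$ is given by $P^{-1} [u] = \min \{ E [v] + N [y] : v + \Pi y = u \}$. An eigenvector $u$ of
  $P A$ with nonzero eigenvalue is $P^{-1}$-orthogonal to $\ker A$ and therefore minimizes $P^{-1} [\cdot]$ on $u + \ker A$. The eigenvalue is
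  $A [u] / P^{-1} [u]$, and both bounds follow.
\end{proof}

\section{Vertex-patch estimates for rigid body modes and pressure constants}
\label{sec-patch}

The two estimates of this section are the counterparts of those for the anti-symmetric and the volumetric stress in
\cite[Sect.\ 5]{BerKobMolSta:18}. They are formulated in terms of
\begin{equation}
  ||| \bv |||_T^2 = \| \nabla \bv \|_T^2 + H_T^{-2} \| \bv \|_T^2 \quad \mbox{and} \quad
  s (q) = \sup_{\bv \in H_0^1 (\Omega)^d} \frac{( q , \div \bv )^2}{\| \nabla \bv \|^2} \: ,
\end{equation}
where $( \cdot , \cdot )$ and $\| \cdot \|$ refer to $L^2 (\Omega)$. Note that $s^{1/2}$ is a seminorm with $s (q) \lesssim \| q \|^2$.

\begin{lemma}
  \label{lemma-patch}
  For each $\bu \in \bV_h$ there are $\brho_z \in \RM$, $z \in \cV$, with $\brho_z = {\bf 0}$ for $z \in \Gamma_D$ and
  \begin{equation}
    \sum_T \sum_{z \in T} \mu_T ||| \bu - \brho_z |||_T^2 \lesssim a ( \bu , \bu ) \: .
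    \label{eq:patch_Korn}
  \end{equation}
  For each $q \in L^2 (\Omega)$ there are $c_z \in \R$, $z \in \cV$, with
  \begin{equation}
    \sum_T \sum_{z \in T} \| q - c_z \|_T^2 \lesssim s (q) \: .
    \label{eq:patch_div}
  \end{equation}
\end{lemma}

\begin{proof}
  On a shape-regular simplex $T$, Korn's inequality and the inf-sup condition for the divergence hold with uniform constants
  (see \cite{AcoDur:17}). This means that
  \begin{equation}
    ||| \bu - \brho_T |||_T \lesssim \| \beps (\bu) \|_T \quad \mbox{and} \quad
    \| q - q_T \|_T \lesssim \sup_{\bv \in H_0^1 (T)^d} \frac{( q , \div \bv )_T}{\| \nabla \bv \|_T}
    \label{eq:simplex}
  \end{equation}
  for some $\brho_T \in \RM$ and the mean value $q_T$ of $q$ on $T$.

  An anti-symmetric matrix is determined by its action on a hyperplane. By scaling, we thus have
  $||| \brho |||_T^2 \lesssim H_T^{-1} \| \brho \|_F^2$ for $\brho \in \RM$ whenever the element $T$ and the side $F$ belong to the same
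  patch. If $F = T' \cap T''$, the trace inequality and (\ref{eq:simplex}) give
  \[
    ||| \brho_{T'} - \brho_{T''} |||_T \lesssim H_T^{-1/2} \left( \| \bu - \brho_{T'} \|_F + \| \bu - \brho_{T''} \|_F \right)
    \lesssim \| \beps (\bu) \|_{T'} + \| \beps (\bu) \|_{T''} \: .
  \]
  In the same way, $||| \brho_{T'} |||_T \lesssim \| \beps (\bu) \|_{T'}$ if $T'$ has a side in $\Gamma_D$. Set $\brho_z = {\bf 0}$ for
  $z \in \Gamma_D$ and $\brho_z = \brho_{T_z}$ otherwise. Summation along the chain of Assumption \ref{ass-patch} yields
  \[
    \mu_T ||| \bu - \brho_z |||_T^2 \lesssim \sum_{T' \subset \omega_z} \mu_{T'} \| \beps (\bu) \|_{T'}^2
    \quad \mbox{for all } T \subset \omega_z \: ,
  \]
  and (\ref{eq:patch_Korn}) follows from the bounded overlap of the patches.

  For (\ref{eq:patch_div}), define $s_z (q)$ like $s (q)$ but with test functions supported in $\omega_z$. Let $F = T' \cap T''$ be a side
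  between two elements of $\omega_z$, and let $\bv$ be its unit normal multiplied by the product of the hat functions of its vertices. The
  flux of $\bv$ through $F$ is $\simeq H_{T'}^{d-1}$, and $\| \nabla \bv \| \simeq H_{T'}^{d/2 - 1}$. Splitting $q$ in $( q , \div \bv )$ into
  its element means and the remainder, we obtain
  \[
    H_{T'}^{d/2} | q_{T'} - q_{T''} | \lesssim s_z (q)^{1/2} + \| q - q_{T'} \|_{T'} + \| q - q_{T''} \|_{T''} \lesssim s_z (q)^{1/2} \: .
  \]
  Hence $\| q - c_z \|_{\omega_z}^2 \lesssim s_z (q)$ for $c_z = q_{T_z}$. Finally, choose $\bv_z$ supported in $\omega_z$ with
  $( q , \div \bv_z ) = \| \nabla \bv_z \|^2 = s_z (q)$. Their sum $\bv$ satisfies $( q , \div \bv ) = \sum_z s_z (q)$ and
  $\| \nabla \bv \|^2 \leq (d+1) \sum_z s_z (q)$, so that $\sum_z s_z (q) \leq (d+1) s (q)$.
\end{proof}

\section{Reduction to a network of rigid body modes}
\label{sec-network}

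For a point $x \in \R^d$ and a length $\ell > 0$, we equip $\RM$ with the norm
\begin{equation}
  | \brho |_{x,\ell} = \left( | \brho (x) |^2 + \ell^2 | \nabla \brho |^2 \right)^{1/2} \: ,
\end{equation}
where $| \nabla \brho |$ is the Frobenius norm. Since $| \brho (x') - \brho (x) | \leq | x' - x | \, | \nabla \brho |$, these norms satisfy
\begin{equation}
  | \brho |_{x',\ell} \leq \left( 1 + \frac{| x' - x |}{\ell} \right) | \brho |_{x,\ell} \quad \mbox{and} \quad
  | \brho |_{x,\ell} \leq | \brho |_{x,t \ell} \leq t \, | \brho |_{x,\ell} \mbox{ for } t \geq 1 \: .
  \label{eq:two_rules}
\end{equation}
The vertices on $\Gamma_D$ are called grounded. If there are none, one arbitrary vertex $z_0$ is grounded. Let $Y$ be the space of all
families $\brho = ( \brho_z )_{z \in \cV}$ in $\RM$ which vanish at the grounded vertices. We fix one vertex $x_T$ of each $T \in \cT_H$ and
define, for $\brho \in Y$ and $\bv \in \bV_h$,
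\begin{equation}
  \begin{split}
    N [\brho] & = \sum_T \mu_T H_T^{d-2} \sum_{z , z' \in T} | \brho_z - \brho_{z'} |_{x_T,1}^2 \: , \\
    \Pi \brho & = \sum_{z \in \cV} \brho_z (z) \, \phi_z \in \bV_h \: , \qquad E [\bv] = \sum_T \mu_T ||| \bv |||_T^2 \: .
  \end{split}
  \label{eq:network}
\end{equation}
The form $E$ does not couple the components of $\bv$. The next result therefore moves the entire difficulty of the elasticity system to $N$.

\begin{proposition}
  \label{prop-network}
  Let $A$ be the stiffness matrix of (\ref{eq:problem}). Every nonzero eigenvalue $t$ of $( E^{-1} + \Pi N^{-1} \Pi^T ) A$ satisfies
  $\Lambda^{-2} \lesssim t \lesssim 1$.
\end{proposition}

\begin{proof}
  The form $N$ is positive definite, because the mesh is connected and a vertex is grounded. For a single mode $\brho \in \RM$ we have
  $||| \brho |||_T^2 \simeq H_T^{d-2} | \brho |_{x_T,H_T}^2$ and thus
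  \begin{equation}
    ||| \brho |||_T^2 \lesssim H_T^{d-2} | \brho |_{x_T,1}^2 \lesssim \Lambda^2 ||| \brho |||_T^2 \: .
    \label{eq:mode_norms}
  \end{equation}
  For $\brho \in Y$ and a vertex $z'$ of $T$, the identity $\Pi \brho - \brho_{z'} = \sum_{z \in T} ( \brho_z - \brho_{z'} ) (z) \, \phi_z$
  holds on $T$, since $\brho_{z'}$ is affine. It implies
  \begin{equation}
    \| \beps (\Pi \brho) \|_T \leq ||| \Pi \brho - \brho_{z'} |||_T \lesssim \sum_{z \in T} ||| \brho_z - \brho_{z'} |||_T \: .
    \label{eq:gluing}
  \end{equation}
  From (\ref{eq:material}), (\ref{eq:mode_norms}) and (\ref{eq:gluing}) we get $A [\bv + \Pi \brho] \lesssim E [\bv] + N [\brho]$.

  Conversely, let $\bu \in \bV_h$ and take $\brho_z$ from Lemma \ref{lemma-patch}. If $\Gamma_D = \emptyset$, subtract
  $\brho_{z_0} \in \ker A$ from $\bu$ and from all $\brho_z$, which leaves (\ref{eq:patch_Korn}) unchanged. Then $\brho \in Y$. Writing
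  $\brho_z - \brho_{z'} = ( \bu - \brho_{z'} ) - ( \bu - \brho_z )$, we deduce $N [\brho] \lesssim \Lambda^2 A [\bu]$ from
  (\ref{eq:patch_Korn}) and (\ref{eq:mode_norms}), and $E [\bu - \Pi \brho] \lesssim A [\bu]$ from (\ref{eq:patch_Korn}) and
  (\ref{eq:gluing}). Lemma \ref{lemma-auxiliary} now applies.
\end{proof}

We will approximate $N$ by forms in which the length $1$ in (\ref{eq:network}) is replaced by larger and larger $\ell$. The following
interpretation motivates this but is not used in the proofs. These forms are discrete versions of the Cosserat energy
$\| \nabla \bu - \Theta \|^2 + \ell^2 \| \nabla \Theta \|^2$ with an independent anti-symmetric field $\Theta$. The stress
$\nabla \bu - \Theta$ is no longer symmetric. Its anti-symmetric part enters the complementary energy through a negative norm with weight
$\ell^{-2}$, so that symmetry is effectively tested only with functions which vary slowly on the scale $\ell$. Below that scale the rows of
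the stress are independent, and this is what the first inequality in (\ref{eq:two_rules}) expresses.

\section{Separators, scalar elimination and the W-cycle}
\label{sec-tools}

Let $J$ be the smallest positive integer with $2^J > 2 d (J+1) n$, so that $J = O (\log n)$. For a shift
$\xi \in \{ 0 , \ldots , 2^J - 1 \}^d$, the cubes of level $j = 0 , \ldots , J$ are the sets $\xi + 2^j ( m + [0,1)^d )$, $m \in \Z^d$. For
$j < J$, each of them lies in one cube of level $j+1$, its parent. Let $\cC_j$ be the set of elements of $\cT_H$ whose vertices do not all
lie in the same cube of level $j$. We put $\cV_0 = \cV$ and denote by $\cV_{j+1}$ the set of vertices of the elements in $\cC_j$. Clearly,
$\cV_{j+1} \subseteq \cV_j$.

\begin{lemma}
  \label{lemma-separators}
  For at least half of all shifts $\xi$,
  \begin{equation}
    \cV_{J+1} = \emptyset \quad \mbox{and} \quad \sum_{j=0}^J 2^j \, \# \cV_j \lesssim n \log n \: .
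    \label{eq:separators}
  \end{equation}
\end{lemma}

\begin{proof}
  Let $[ \alpha , \beta ]$ be the projection of $T$ onto the $i$-th coordinate axis. The vertices of $T$ are separated in this direction at
  level $j$ only if $( \alpha , \beta ]$ meets $\xi_i + 2^j \Z$. Since $\beta - \alpha \leq 1$, this interval contains at most one integer, and
  the event has probability at most $2^{-j}$ for a uniformly distributed shift. The expectation of $\sum_j 2^j \# \cC_j$ is therefore at most
  $d (J+1) n$. By Markov's inequality, the sum is at most $2 d (J+1) n < 2^J$ with probability at least $1/2$. This gives both assertions.
\end{proof}

A shift can be tested in $\tO (n)$ operations, and $O (\log n)$ trials find a good one with probability at least $1 - 1/(2n)$. It is kept
fixed from now on.

The Laplacian of a graph with edge weights $w_{ab} > 0$ is the form $L [x] = \sum w_{ab} ( x_a - x_b )^2$, summed over the edges. Parallel
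edges are merged and loops are dropped. The only algorithmic result about graphs that we need is the approximate partial Cholesky
factorization of Durfee, Kyng, Peebles, Rao and Sachdeva \cite[Sect.\ 4]{DurKynPeeRaoSac:17}, which extends \cite{KynSac:16}.

\begin{theorem}
  \label{thm-cholesky}
  There are an absolute constant $c$ and a randomized algorithm with the following property. Let $L$ be the Laplacian of a connected
  weighted graph with $m$ edges, let $t \geq 1$ of its nodes be marked as terminals, and let $\delta , \eta \in (0,1/2]$. With probability at
  least $1 - \eta$, the algorithm returns after $O ( m \delta^{-2} \log^c (m/\eta) )$ operations sparse matrices $U$, $D$, $L'$ such that
  \begin{equation}
    U^T \diag ( D , L' ) \, U \approx_\delta L \: .
    \label{eq:cholesky}
  \end{equation}
  Here, $U$ is unit triangular in a suitable ordering and satisfies $(U x)_a = x_a$ for all terminals $a$, $D$ is a positive diagonal matrix
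  on the other nodes, and $L'$ is the Laplacian of a graph on the terminals with $O ( t \delta^{-2} \log^c (m/\eta) )$ edges.
\end{theorem}

Our graphs may contain a special node, the ground, whose value is fixed to zero. It will always be a terminal, so that (\ref{eq:cholesky})
remains valid when its row and column are deleted. We then speak of a grounded Laplacian. If the ground is the only terminal,
(\ref{eq:cholesky}) is a complete factorization. The running time also bounds the number of nonzeros of $U$ and hence the cost of applying
$U^{-1}$. Theorem \ref{thm-cholesky} will be called $O (n J)$ times. Taking $\eta$ as a small multiple of $1/(n^2 J)$, all calls succeed with
probability at least $1 - 1/(2n)$, and we argue on this event.

In view of (\ref{eq:separators}), level $j$ may be visited $2^j$ times. The next lemma shows that two visits of the following level make
up for a factor four in the condition number, with only an additive loss. It is the borderline case of the recursion in \cite{AxeVas:90}.

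\begin{lemma}
  \label{lemma-cycle}
  Let $X_0 \supseteq \ldots \supseteq X_{J+1} = \{ 0 \}$ be coordinate spaces, let $A_j$ be positive definite on $X_j$, and let $\delta > 0$.
  For $j = 0 , \ldots , J$, assume that $U_j$ is invertible on $X_j$, that $S_j$ is a symmetric matrix on $X_{j+1}$ and $D_j$ one on the
  remaining coordinates of $X_j$, and that
  \begin{equation}
    U_j^T \diag ( D_j , S_j ) \, U_j \approx_\delta A_j \: , \qquad e^{- \delta} S_j \preceq A_{j+1} \preceq 4 e^\delta S_j \: ,
    \label{eq:hierarchy}
  \end{equation}
  the second condition being void for $j = J$. Then there is an explicitly given symmetric matrix $P_0$ with
  \begin{equation}
    (J+1)^{-1} e^{- 4 \delta (J+1)} A_0^{-1} \preceq P_0 \preceq A_0^{-1} \: .
  \end{equation}
  Its application requires, for each $j$, $O (2^j)$ applications of $U_j^{-1}$, $U_j^{-T}$, $D_j^{-1}$, $S_j$ and vector operations in $X_j$.
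\end{lemma}

\begin{proof}
  Put $\kappa_j = (J+1-j) e^{4 \delta (J+1-j)}$. We construct $P_j$ with $\kappa_j^{-1} A_j^{-1} \preceq P_j \preceq A_j^{-1}$ by downward
  induction, starting from $P_J = e^{- \delta} U_J^{-1} D_J^{-1} U_J^{-T}$. Given $P_{j+1}$, the eigenvalues of $P_{j+1} S_j$ lie between
  $\alpha = ( 4 e^\delta \kappa_{j+1} )^{-1}$ and $\beta = e^\delta$ due to (\ref{eq:hierarchy}). With $\sigma = \alpha + \beta$, define
  \[
    R_j = \frac{4}{\sigma} P_{j+1} - \frac{4}{\sigma^2} P_{j+1} S_j P_{j+1} \: , \qquad
    P_j = e^{- \delta} U_j^{-1} \diag ( D_j^{-1} , R_j ) \, U_j^{-T} \: .
  \]
  The eigenvalues of $R_j S_j$ are of the form $4 t (\sigma - t) / \sigma^2$ with $t \in [ \alpha , \beta ]$ and hence lie in
  $[ 4 \alpha \beta / \sigma^2 , 1 ]$, where
  \[
    \frac{\sigma^2}{4 \alpha \beta} = \frac{\beta}{4 \alpha} + \frac{1}{2} + \frac{\alpha}{4 \beta} \leq e^{2 \delta} \kappa_{j+1} + 1 \: .
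  \]
  The first relation in (\ref{eq:hierarchy}) now gives $e^{- 2 \delta} ( e^{2 \delta} \kappa_{j+1} + 1 )^{-1} A_j^{-1} \preceq P_j \preceq A_j^{-1}$.
  Since $e^{4 \delta} ( \kappa_{j+1} + 1 ) \leq \kappa_j$, the induction is complete. One application of $P_j$ needs two of $P_{j+1}$ and one
  of each of the four matrices of level $j$, which proves the operation count.
\end{proof}

\section{Solution in nearly linear time: Compressible materials}
\label{sec-compressible}

We now construct a hierarchy (\ref{eq:hierarchy}) for the network $N$. Set
\begin{equation}
  \delta = \frac{1}{J+1} \: , \qquad \ell_j = \frac{2^j \sqrt{d}}{\delta} \: .
\end{equation}
For a cube $Q$ of level $j$ with center $x_Q$, let $W_Q$ be the form $| \cdot |_{x_Q,\ell_j}^2$ on $\RM$. Every point of the closure of $Q$ has
distance at most $\delta \ell_j / 2$ from $x_Q$, and the center of the parent $Q'$ is such a point. Since $(1 + \delta/2)^2 \leq e^\delta$, we
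infer from (\ref{eq:two_rules}) that
\begin{equation}
  | \cdot |_{x,\ell_j}^2 \approx_\delta W_Q \mbox{ for } x \in \overline{Q} \: , \qquad
  e^{- \delta} W_Q \preceq W_{Q'} \preceq 4 e^\delta W_Q \: .
  \label{eq:weights}
\end{equation}
On each level, an element $T$ is assigned to the cube which contains $x_T$. All grounded vertices are identified with the ground, and $X_j$
is the space of $\RM$-valued functions on the remaining vertices in $\cV_j$. In particular, $X_0 = Y$ and $X_{J+1} = \{ 0 \}$. The matrices of
the hierarchy have the form
\begin{equation}
  A_j = \sum_{Q \mbox{ \scriptsize of level } j} L_Q \otimes W_Q
  \label{eq:level_matrix}
\end{equation}
with scalar Laplacians $L_Q$. If $L_Q$ has the weights $w_{ab}$, then $L_Q \otimes W_Q$ is the form $\sum w_{ab} W_Q [\brho_a - \brho_b]$.
Only cubes with $L_Q \neq 0$ are stored. On level $0$ we take
\[
  L_Q [x] = \sum_{T : \, x_T \in Q} \mu_T H_T^{d-2} \sum_{z , z' \in T} ( x_z - x_{z'} )^2 \: ,
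\]
for which (\ref{eq:two_rules}) and (\ref{eq:weights}) yield
\begin{equation}
  e^{- \delta} N \preceq A_0 \preceq e^\delta \ell_0^2 N \: .
  \label{eq:level_zero}
\end{equation}

\begin{proposition}
  \label{prop-hierarchy}
  Matrices satisfying (\ref{eq:hierarchy}) with this $A_0$ can be computed in $\tO (n)$ operations in such a way that $U_j^{-1}$,
  $U_j^{-T}$, $D_j^{-1}$ and $S_j$ are applied in $\tO ( \# \cV_j )$ operations.
\end{proposition}

\begin{proof}
  We maintain three properties, all of which hold for $j = 0$:
  \begin{itemize}
    \item[(a)] $A_j$ has the form (\ref{eq:level_matrix}) and is positive definite on $X_j$;
    \item[(b)] apart from the ground, every node of the graph of $L_Q$ belongs to $\cV_j$ and is a vertex of an element assigned to $Q$;
    \item[(c)] the graphs of level $j$ have $\tO ( \# \cV_j )$ edges in total.
  \end{itemize}

  {\em Step 1.} Mark the ground and the vertices in $\cV_{j+1}$ as terminals. If $z$ is not a terminal, then no element containing $z$ lies in
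  $\cC_j$. All these elements are thus assigned to the cube which contains $z$, and by (b) the node $z$ occurs in the graph of no other cube.
  By (a), it does occur in that one. Moreover, each connected component of the graph of $L_Q$ contains a terminal. Otherwise a family which
  is constant on this component and zero elsewhere would lie in the kernel of $A_j$. Applying Theorem \ref{thm-cholesky} to each component,
  we obtain
  \[
    U_Q^T \diag ( D_Q , L_Q' ) \, U_Q \approx_\delta L_Q \: .
  \]
  This relation is preserved under the tensor product with $W_Q$ and under summation over $Q$. Let $U_j$ leave the terminal values
  unchanged and act at every other node $z$ by the row of the one matrix $U_Q$ in which $z$ occurs. Let $D_j$ be block diagonal with the
  blocks $( D_Q )_{zz} W_Q$. Then $U_j$ is unit triangular in a suitable ordering, and the first relation in (\ref{eq:hierarchy}) holds with
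  \[
    S_j = \sum_{Q \mbox{ \scriptsize of level } j} L_Q' \otimes W_Q \: .
  \]
  In particular, $S_j$ is positive definite.

  {\em Step 2.} For $j < J$ and a cube $Q'$ of level $j+1$, let $L_{Q'}$ be the sum of the $L_Q'$ over its children. Then $A_{j+1}$ arises from
  $S_j$ when each $W_Q$ is replaced by the form of the parent. The second relation in (\ref{eq:hierarchy}) thus follows from
  (\ref{eq:weights}). This also gives (a) on level $j+1$, and (b) is inherited from the children.

  {\em Step 3.} A component with $t$ terminals contributes $\tO (t)$ edges to $L_Q'$, and none if $t = 1$. This is $\tO (t')$, where $t'$ counts
  its terminals other than the ground. By (b), each vertex occurs in a bounded number of graphs. Hence (c) holds on level $j+1$. The
  logarithmic factors do not accumulate, because all graphs have $O (n^2)$ edges and this number enters the size of $L_Q'$ only through its
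  logarithm. By (c) and Theorem \ref{thm-cholesky}, the matrices of level $j$ are computed and applied in $\tO ( \# \cV_j )$ operations.
\end{proof}

Lemma \ref{lemma-cycle} provides a matrix $P_0$ whose application costs $\sum_j 2^j \, \tO ( \# \cV_j ) = \tO (n)$ operations by
(\ref{eq:separators}). Since $\delta (J+1) = 1$ and $\ell_0^2 = d (J+1)^2$, we obtain from (\ref{eq:level_zero}) that
\begin{equation}
  ( \log n )^{-3} N^{-1} \lesssim P_0 \lesssim N^{-1} \: .
  \label{eq:network_solver}
\end{equation}
The form $E$ is treated as in \cite{BomHenVav:08}. For a scalar polynomial $v$ with values $v_a$ at the Lagrange nodes of an element
$K \in \cT_h$ of diameter $h_K$, scaling shows that
\begin{equation}
  \| \nabla v \|_K^2 \simeq h_K^{d-2} \sum_{a,b} ( v_a - v_b )^2 \: , \qquad \| v \|_K^2 \simeq h_K^d \sum_a v_a^2 \: .
  \label{eq:lumping}
\end{equation}
In each component, $E$ is therefore equivalent to a grounded Laplacian with $O (n)$ edges. Its complete factorization by Theorem
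\ref{thm-cholesky} gives $\widehat{E} \simeq E$ such that $\widehat{E}^{-1}$ is applied in $\tO (n)$ operations. Our preconditioner is
\begin{equation}
  P = \widehat{E}^{-1} + \Pi P_0 \Pi^T \: .
\end{equation}
By Proposition \ref{prop-network} and (\ref{eq:network_solver}), the ratio $\kappa$ of the largest to the smallest nonzero eigenvalue of $P A$ is
$O ( \Lambda^2 \log^3 n )$. The matrices $A$ and $\Pi$ have $O (n)$ nonzeros, and the preconditioned conjugate gradient method reduces the energy
error of a consistent system by a factor $\tau$ in $O ( \kappa^{1/2} \log (1/\tau) )$ steps. This proves our main result.

\begin{theorem}
  \label{thm-main}
  Let (\ref{eq:material}) and Assumption \ref{ass-patch} hold. There is a randomized setup of $\tO (n)$ operations which succeeds with
  probability at least $1 - 1/n$. After a successful setup, for every admissible $f$ and every $\tau \in (0,1/2]$, a function
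  $\widetilde{\bu}_h \in \bV_h$ with
  \[
    a ( \bu_h - \widetilde{\bu}_h , \bu_h - \widetilde{\bu}_h ) \leq \tau^2 a ( \bu_h , \bu_h )
  \]
  is computed in $\tO ( \Lambda \, n \log (1/\tau) )$ operations. The hidden constants do not depend on $\Omega$, on $\Gamma_D$, on the
  contrast of the numbers $\mu_T$ or on the grading of $\cT_h$.
\end{theorem}

The edges $e = [z,z']$ of $\cT_H$, with unit tangents $\bt_e$ and stiffnesses $\gamma_e > 0$, form a truss with the energy
$\sum_e \gamma_e ( \bt_e \cdot ( \bu_z - \bu_{z'} ) )^2$. This is the setting of \cite{DaiSpi:07,KynPenSchZha:18}.

\begin{corollary}
  Consider a connected truss formed by a conforming mesh of $n$ shape-regular simplices in $\R^d$ whose vertex patches are connected
  through sides. If the lengths and the stiffnesses of the bars lie between fixed positive constants, then consistent systems in its
  stiffness matrix are solved to relative accuracy $\tau$ in the energy norm with $\tO ( n \log (1/\tau) )$ operations and with probability
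  at least $1 - 1/n$.
\end{corollary}

\begin{proof}
  For the piecewise linear interpolant $\bu$ of the nodal displacements and an edge $e$ of $T$, we have
  $| \bt_e \cdot ( \bu_z - \bu_{z'} ) | = |e| \, | \bt_e^T \beps (\bu)|_T \, \bt_e |$. The matrices $\bt_e \bt_e^T$, $e \subset T$, form a basis of
  the symmetric matrices which is uniformly stable by shape regularity. Hence (\ref{eq:material}) holds with $\mu_T = 1$, and Theorem
  \ref{thm-main} applies with $\cT_h = \cT_H$, $\Gamma_D = \emptyset$ and bounded $\Lambda$.
\end{proof}

\section{Solution in nearly linear time: The incompressible limit}
\label{sec-incompressible}

The constants in (\ref{eq:material}) deteriorate as the Lam\'e parameter $\lambda$ grows. In this section we remove this dependence for a
homogeneous clamped body. Let $\Gamma_D = \partial \Omega$, $\mu_T = 1$ and $\lambda \in [1,\infty]$, the shear modulus being normalized to
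$1/2$. Let $\bV_h \times Q_h$ be the Taylor-Hood pair of continuous piecewise polynomials of degrees $k+1$ and $k$, $k \geq 1$, on $\cT_h$. The
discrete problem reads
\begin{equation}
  \begin{split}
    ( \beps (\bu_h) , \beps (\bv) ) + ( p_h , \div \bv ) & = f (\bv) \quad \mbox{for all } \bv \in \bV_h \: , \\
    ( \div \bu_h , q ) - \lambda^{-1} ( p_h , q ) & = 0 \quad \mbox{for all } q \in Q_h \: ,
  \end{split}
  \label{eq:mixed}
\end{equation}
with pressures taken modulo constants if $\lambda = \infty$. In addition to Assumption \ref{ass-patch}, we suppose that the vertex patches of
$\cT_h$ are connected through sides and that each element of $\cT_h$ has a vertex in $\Omega$. We write $A$, $B$ and $M$ for the stiffness,
divergence and pressure mass matrices. Integration by parts and density show that
\begin{equation}
  ( \div \bv , \div \bw ) = ( \nabla \bv , (\nabla \bw)^T ) \quad \mbox{for all } \bv \in H_0^1 (\Omega)^d , \: \bw \in H^1 (\Omega)^d \: .
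  \label{eq:null_Lagrangian}
\end{equation}
The choice $\bw = \bv$ gives $A [\bv] \simeq \| \nabla \bv \|^2$. By (\ref{eq:lumping}) and Theorem \ref{thm-cholesky}, we can thus compute
$\widehat{A} \simeq A$ whose inverse is applied in $\tO (n)$ operations. What is needed is a preconditioner for the pressure Schur complement
$S_h = B A^{-1} B^T + \lambda^{-1} M$.

As before, we first pass to the vertices of $\cT_H$. For continuous piecewise linear $\bv$ and $q$ on $\cT_H$, where $\bv$ vanishes on
$\partial \Omega$, define
\begin{equation}
  \begin{split}
    L [\bv] & = \sum_T H_T^{d-2} \sum_{z,z' \in T} | \bv (z) - \bv (z') |^2 \: , \qquad
    G [q] = \sup_{\bv} \frac{( q , \div \bv )^2}{L [\bv]} \: , \\
    C [q] & = \sum_T H_T^d \Big( \sum_{z,z' \in T} ( q (z) - q (z') )^2 + \lambda^{-1} \sum_{z \in T} q (z)^2 \Big) \: ,
  \end{split}
\end{equation}
with $G = 0$ if there is no interior vertex. If $\lambda = \infty$, we require $q (z_0) = 0$ at one vertex $z_0$. Then $C$ and each component of
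$L$ are positive definite grounded Laplacians. With the local mesh size $H$, we have $L [\bv] \simeq \| \nabla \bv \|^2$ and
$C [q] \simeq \| H \nabla q \|^2 + \lambda^{-1} \| q \|^2$. In this section, $\Pi$ denotes the inclusion of these pressures into $Q_h$.

\begin{proposition}
  \label{prop-pressure}
  We have $S_h [q] \simeq s (q) + \lambda^{-1} \| q \|^2$ for $q \in Q_h$. Every nonzero eigenvalue $t$ of
  $( M^{-1} + \Pi ( G + C )^{-1} \Pi^T ) S_h$ satisfies $t \simeq 1$.
\end{proposition}

\begin{proof}
  {\em Step 1.} We follow Verf\"urth's argument \cite{Ver:84}. The Cl\'ement interpolant $I \bv$ of $\bv \in H_0^1 (\Omega)^d$ with zero
  boundary values satisfies $\| \nabla I \bv \| + \| h^{-1} ( \bv - I \bv ) \| \lesssim \| \nabla \bv \|$, where $h$ is the local mesh size of
  $\cT_h$. Only Poincar\'e and Friedrichs inequalities on patches enter here. The identity
  $( q , \div \bv ) = ( q , \div I \bv ) - ( \nabla q , \bv - I \bv )$ and its analogue on $\cT_H$ imply
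  \begin{equation}
    s (q) \lesssim ( B A^{-1} B^T ) [q] + \| h \nabla q \|^2 \: , \qquad s (q_H) \lesssim G [q_H] + \| H \nabla q_H \|^2
    \label{eq:Verfuerth}
  \end{equation}
  for $q \in Q_h$ and for continuous piecewise linear $q_H$ on $\cT_H$. With the hat functions $\psi_a$ of $\cT_h$, put
  \[
    \bv = \sum_{e = [a,b]} |e|^2 \psi_a \psi_b \, ( \bt_e \cdot \nabla q ) \, \bt_e \: ,
  \]
  the sum extending over the edges of $\cT_h$ with an end point in $\Omega$. The derivative $\bt_e \cdot \nabla q$ is continuous across the sides
  which contain $e$, and $\psi_a \psi_b$ vanishes on all other sides and on $\partial \Omega$. Thus $\bv \in \bV_h$. In each element, the edges
  at an interior vertex span $\R^d$, and scaling gives $- ( q , \div \bv ) = ( \nabla q , \bv ) \gtrsim \| h \nabla q \|^2$ and
  $\| \nabla \bv \| \lesssim \| h \nabla q \|$. Hence $\| h \nabla q \|^2 \lesssim ( B A^{-1} B^T ) [q] \lesssim s (q)$, and the first assertion
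  follows from (\ref{eq:Verfuerth}).

  {\em Step 2.} By Step 1 and $\lambda \geq 1$, we have $S_h [q + \Pi q_H] \lesssim \| q \|^2 + ( G + C ) [q_H]$. Conversely, let $q \in Q_h$, take
  $c_z$ from Lemma \ref{lemma-patch} and set $q_H = \sum_z c_z \phi_z$. If $\lambda = \infty$, first subtract $c_{z_0}$ from $q$ and from all $c_z$.
  Since $q - q_H = \sum_z ( q - c_z ) \phi_z$, estimate (\ref{eq:patch_div}) gives $\| q - q_H \|^2 \lesssim s (q)$. Together with the triangle
  inequality, it also gives $C [q_H] \lesssim s (q) + \lambda^{-1} \| q \|^2$. Finally,
  $G [q_H] \lesssim s (q_H) \lesssim s (q) + \| q - q_H \|^2 \lesssim s (q)$. Lemma \ref{lemma-auxiliary} completes the proof.
\end{proof}

The forms $G + \ell^2 C$ now take over the role of the stiffened networks. For large $\ell$, the coupling between $\bv$ and $q$ can be moved to
the separators in the following way. Let $\by_j$ be the continuous piecewise linear field on $\cT_H$ with $\by_j (z) = z - x_Q$, where $Q$ is the
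cube of level $j$ which contains $z$, and define
\begin{equation}
  b_j ( \bv , q ) = ( q , \div \bv ) - \frac{1}{d-1} \left( q , \div \bv \, \div \by_j - \nabla \bv : ( \nabla \by_j )^T \right) \: .
  \label{eq:moved_coupling}
\end{equation}
On an element $T \notin \cC_j$, the gradient of $\by_j$ is the identity and the two integrands cancel. Therefore $b_j$ involves only the nodal
values in $\cV_{j+1}$, and its matrix $B_j$ has $O ( \# \cV_{j+1} )$ nonzeros. On the other hand, (\ref{eq:null_Lagrangian}) with
$\bw = q \by_j$ shows that
\[
  b_j ( \bv , q ) - ( q , \div \bv ) = \frac{1}{d-1} \left( \nabla q , ( \div \bv ) \by_j - ( \nabla \bv ) \by_j \right) \: .
\]
Since $| \by_j | \lesssim 2^j$ and $\| \nabla q \| \leq \Lambda \| H \nabla q \|$, there is a constant $c_0 \geq 1$, depending only on $d$ and the
shape regularity, such that $G_j [q] = \sup_{\bv} b_j ( \bv , q )^2 / L [\bv]$ satisfies
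\begin{equation}
  \left| G_j [q]^{1/2} - G [q]^{1/2} \right| \leq c_0 \Lambda 2^j \, C [q]^{1/2} \: .
  \label{eq:moved_error}
\end{equation}
We keep $\delta = 1/(J+1)$ but now choose $\ell_j = 4 c_0 \Lambda 2^j / \delta$, and we set $\Sigma_j = G_j + \ell_j^2 C$. By
(\ref{eq:moved_error}), the square root of $\Sigma_j [q]$ lies between $1 - \delta/4$ and $1 + \delta/4$ times that of $( G + \ell_j^2 C ) [q]$.
Consequently,
\begin{equation}
  \Sigma_j \approx_\delta G + \ell_j^2 C \quad \mbox{and} \quad
  e^{- 2 \delta} \Sigma_j \preceq \Sigma_{j+1} \preceq 4 e^{2 \delta} \Sigma_j \: .
  \label{eq:pressure_levels}
\end{equation}

\begin{proposition}
  \label{prop-pressure_hierarchy}
  Matrices satisfying (\ref{eq:hierarchy}) with $A_0 = \Sigma_0$ and with $3 \delta$ in place of $\delta$ can be computed in $\tO (n)$
  operations in such a way that $U_j^{-1}$, $U_j^{-T}$, $D_j^{-1}$ and $S_j$ are applied in $\tO ( \# \cV_j )$ operations. The matrices $A_j$
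  need not be formed.
\end{proposition}

\begin{proof}
  For a positive definite form $\Phi$ on nodal values, let $\Phi_{(j)}$ be its Schur complement onto $\cV_j$, i.e., its minimum over the values
  outside of $\cV_j$. This operation preserves the order $\preceq$. Let $X_j$ be the space of the free pressure values in $\cV_j$, and set
  $A_j = ( \Sigma_j )_{(j)}$. Since $b_j$ only involves $\cV_{j+1}$, we have
  \begin{equation}
    G_j = B_j L_{(j+1)}^{-1} B_j^T \: , \quad A_j = G_j + \ell_j^2 C_{(j)} \: , \quad
    ( \Sigma_j )_{(j+1)} = G_j + \ell_j^2 C_{(j+1)} \: .
    \label{eq:exact_levels}
  \end{equation}

  {\em Step 1.} Put $\delta' = \delta / (J+1)$ and $C^0 = C$. For $j = 0 , \ldots , J$, apply Theorem \ref{thm-cholesky} to $C^j$, with the ground
  and the vertices in $\cV_{j+1}$ as terminals, to obtain
  \[
    U_j^T \diag ( D_j' , C^{j+1} ) \, U_j \approx_{\delta'} C^j \: .
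  \]
  The Schur complement of the left-hand side onto $\cV_{j+1}$ is $C^{j+1}$. By induction, $C^j$ is thus a positive definite grounded Laplacian
  with $\tO ( \# \cV_j )$ edges and $C^j \approx_{j \delta'} C_{(j)}$. The same construction is carried out for $L$. Its factors from the levels
  $j+1 , \ldots , J$ combine to a complete factorization $\widehat{L}_{j+1} \approx_{(J-j) \delta'} L^{j+1}$. Hence
  $\widehat{L}_{j+1} \approx_\delta L_{(j+1)}$, and $\widehat{G}_j = B_j \widehat{L}_{j+1}^{-1} B_j^T \approx_\delta G_j$ is applied in
  $\tO ( \# \cV_{j+1} )$ operations.

  {\em Step 2.} Set $D_j = \ell_j^2 D_j'$ and $S_j = \widehat{G}_j + \ell_j^2 C^{j+1}$. As $U_j$ leaves the values in $\cV_{j+1}$ unchanged,
  (\ref{eq:exact_levels}) gives
  \[
    U_j^T \diag ( D_j , S_j ) \, U_j = \widehat{G}_j + \ell_j^2 \, U_j^T \diag ( D_j' , C^{j+1} ) \, U_j \approx_\delta A_j
  \]
  and $S_j \approx_\delta ( \Sigma_j )_{(j+1)}$. Taking Schur complements onto $\cV_{j+1}$ in the second relation of (\ref{eq:pressure_levels}),
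  we conclude that $e^{- 3 \delta} S_j \preceq A_{j+1} \preceq 4 e^{3 \delta} S_j$. The operation counts follow from Step 1.
\end{proof}

Lemmas \ref{lemma-separators} and \ref{lemma-cycle} again provide a matrix $P_0$ which is applied in $\tO (n)$ operations. By
(\ref{eq:pressure_levels}) and $1 \leq \ell_0 \lesssim \Lambda \log n$, it satisfies
\[
  \Lambda^{-2} ( \log n )^{-3} ( G + C )^{-1} \lesssim P_0 \lesssim ( G + C )^{-1} \: .
\]
Let $\widehat{M} \simeq M$ be the diagonal of $M$, and set $P = \widehat{M}^{-1} + \Pi P_0 \Pi^T$ and
$\widehat{S}_h = B \widehat{A}^{-1} B^T + \lambda^{-1} M \simeq S_h$. By Proposition \ref{prop-pressure}, the nonzero eigenvalues of
$P \widehat{S}_h$ lie in a known interval whose end points have the ratio $O ( \Lambda^2 \log^3 n )$. A scaled Chebyshev polynomial
$1 - t \chi (t)$ of degree $O ( \Lambda \log^{3/2} n )$ is bounded by $1/2$ in modulus on this interval. The symmetric matrix
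$P' = \chi ( P \widehat{S}_h ) P$ is then applied in $\tO ( \Lambda n )$ operations and satisfies $P' \simeq S_h^{-1}$. For $\lambda = \infty$,
this is understood on the space of pressures modulo constants.

It remains to return to (\ref{eq:mixed}). Let $t \neq 1$ be an eigenvalue of its matrix relative to $\diag ( A , S_h )$. Eliminating the
displacement from the eigenvalue equation gives $t^2 - \vartheta t - 1 = 0$ with $\vartheta = ( B A^{-1} B^T ) [p] / S_h [p] \in [0,1]$, where
$p$ is the pressure part of the eigenvector. All eigenvalues therefore have a modulus between $(\sqrt{5} - 1)/2$ and $(\sqrt{5} + 1)/2$. With
the preconditioner $\diag ( \widehat{A}^{-1} , P' )$, the moduli are still $\simeq 1$. The minimal residual method thus needs
$O ( \log (1/\tau) )$ steps (cf.\ \cite{ElmSilWat:14}), and the residual which it minimizes is equivalent to the error in the norm given by
\begin{equation}
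  ||| ( \bv , q ) |||^2 = \| \nabla \bv \|^2 + s (q) + \lambda^{-1} \| q \|^2 \simeq A [\bv] + S_h [q] \: .
\end{equation}
We have arrived at the counterpart of Theorem \ref{thm-main}.

\begin{theorem}
  \label{thm-incompressible}
  Under the assumptions of this section, there is a randomized setup of $\tO (n)$ operations which succeeds with probability at least
  $1 - 1/n$. After a successful setup, for every $f$ and every $\tau \in (0,1/2]$, an approximation of the solution of (\ref{eq:mixed}) with
  \[
    ||| ( \bu_h - \widetilde{\bu}_h , p_h - \tilde{p}_h ) ||| \leq \tau \, ||| ( \bu_h , p_h ) |||
  \]
  is computed in $\tO ( \Lambda \, n \log (1/\tau) )$ operations. The hidden constants depend only on $d$, $k$ and the shape regularity. In
  particular, they are independent of $\lambda \in [1,\infty]$ and of the inf-sup constant of $\Omega$.
\end{theorem}

The pressure can also be controlled in $L^2 (\Omega)$. Summing the differences of the constants $c_z$ in (\ref{eq:patch_div}) along paths of
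edges gives $\inf_{c \in \R} \| q - c \|^2 \lesssim n^2 \Lambda^d s (q)$. Adding the $L^2$ error of the pressure modulo constants to the
left-hand side in Theorem \ref{thm-incompressible} therefore only replaces $\log (1/\tau)$ by $\log ( n \Lambda / \tau )$ in the operation
count.

\begin{thebibliography}{99}

\bibitem{AcoDur:17}
{\sc G.~Acosta and R.~G. Dur\'an}, {\em Divergence Operator and Related Inequalities}, Springer, New York, 2017.

\bibitem{AxeVas:90}
{\sc O.~Axelsson and P.~S. Vassilevski}, {\em Algebraic multilevel preconditioning methods, II}, SIAM J. Numer. Anal., 27 (1990),
pp.~1569--1590.

\bibitem{BerKobMolSta:18}
{\sc F.~Bertrand, B.~Kober, M.~Moldenhauer, and G.~Starke}, {\em Weakly symmetric stress equilibration and a posteriori error estimation
for linear elasticity}, arXiv preprint, 2018.

\bibitem{Bla:94}
{\sc R.~Blaheta}, {\em Displacement decomposition--incomplete factorization preconditioning techniques for linear elasticity problems},
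Numer. Linear Algebra Appl., 1 (1994), pp.~107--128.

\bibitem{BomHenVav:08}
{\sc E.~G. Boman, B.~Hendrickson, and S.~Vavasis}, {\em Solving elliptic finite element systems in near-linear time with support
preconditioners}, SIAM J. Numer. Anal., 46 (2008), pp.~3264--3284.

\bibitem{ChiOls:00}
{\sc E.~V. Chizhonkov and M.~A. Olshanskii}, {\em On the domain geometry dependence of the LBB condition}, M2AN Math. Model. Numer. Anal.,
34 (2000), pp.~935--951.

\bibitem{DaiSpi:07}
{\sc S.~I. Daitch and D.~A. Spielman}, {\em Support-graph preconditioners for 2-dimensional trusses}, arXiv:cs/0703119, 2007.

\bibitem{DurKynPeeRaoSac:17}
{\sc D.~Durfee, R.~Kyng, J.~Peebles, A.~B. Rao, and S.~Sachdeva}, {\em Sampling random spanning trees faster than matrix multiplication},
in Proc. 49th ACM Symposium on Theory of Computing, 2017, pp.~730--742.

\bibitem{ElmSilWat:14}
{\sc H.~C. Elman, D.~J. Silvester, and A.~J. Wathen}, {\em Finite Elements and Fast Iterative Solvers}, 2nd ed., Oxford University Press,
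Oxford, 2014.

\bibitem{KogSch:22}
{\sc L.~Kogler and J.~Sch\"oberl}, {\em An algebraic multigrid method for elasticity based on an auxiliary topology with edge matrices},
Numer. Linear Algebra Appl., 29 (2022).

\bibitem{KynPenSchZha:18}
{\sc R.~Kyng, R.~Peng, R.~Schwieterman, and P.~Zhang}, {\em Incomplete nested dissection}, in Proc. 50th ACM Symposium on Theory of
Computing, 2018, pp.~404--417.

\bibitem{KynSac:16}
{\sc R.~Kyng and S.~Sachdeva}, {\em Approximate Gaussian elimination for Laplacians -- fast, sparse, and simple}, in Proc. 57th IEEE
Symposium on Foundations of Computer Science, 2016, pp.~573--582.

\bibitem{KynZha:17}
{\sc R.~Kyng and P.~Zhang}, {\em Hardness results for structured linear systems}, in Proc. 58th IEEE Symposium on Foundations of Computer
Science, 2017, pp.~684--695.

\bibitem{LipRosTar:79}
{\sc R.~J. Lipton, D.~J. Rose, and R.~E. Tarjan}, {\em Generalized nested dissection}, SIAM J. Numer. Anal., 16 (1979), pp.~346--358.

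\bibitem{ShkTol:08}
{\sc G.~Shklarski and S.~Toledo}, {\em Rigidity in finite-element matrices: Sufficient conditions for the rigidity of structures and
substructures}, SIAM J. Matrix Anal. Appl., 30 (2008), pp.~7--40.

\bibitem{SpiTen:14}
{\sc D.~A. Spielman and S.-H. Teng}, {\em Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant
linear systems}, SIAM J. Matrix Anal. Appl., 35 (2014), pp.~835--885.

\bibitem{Ver:84}
{\sc R.~Verf\"urth}, {\em Error estimates for a mixed finite element approximation of the Stokes equations}, RAIRO Anal. Num\'er.,
18 (1984), pp.~175--182.

\bibitem{Xu:96}
{\sc J.~Xu}, {\em The auxiliary space method and optimal multigrid preconditioning techniques for unstructured grids}, Computing,
56 (1996), pp.~215--235.

\end{thebibliography}

\end{document}
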